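\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CE}{\mathcal E}
\newcommand{\RH}{\mathrm H}
\newcommand{\Rk}{\mathrm k}
\newcommand{\RK}{\mathrm K}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\AI}{\mathrm{AI}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\eps}{\epsilon}
\newcommand{\s}{{}^{\sigma}\!}

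\begin{document}

\title[Period relations and local periods]{Period relations and local periods for standard $L$-functions of $\GL_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_N$ over a number field $\Rk$, with $N$ even unless $\Rk$ contains a CM field. We prove the period relations predicted by Blasius and Deligne for the critical values of the twists of $L(s,\Pi)$ by all algebraic Hecke characters. Neither of the two hypotheses of Jiang, Sun and Tian, symplectic type and a balanced coefficient system, is needed. If $\Rk$ is solvable over a totally real field there is no condition on the weight, and central values are included. Over any other number field it suffices that the weight be regular. We also prove that the periods are products of local periods at the archimedean places, and that the same local periods govern all base changes of $\Pi$ along towers of cyclic extensions. This holds in all weights over the solvable fields, and under a slightly stronger regularity condition over the others.
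\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It has been known since the work of G. Shimura (\cite{Sh76}) and Y. Manin (\cite{Mn76}) that two periods control the critical values of all Dirichlet twists of a newform. The conjecture of P. Deligne (\cite{De79}) predicts relations of this kind for every motive, and D. Blasius (\cite{Bl97}) drew the consequences for automorphic $L$-functions. For $\GL_{2n}$, D. Jiang, B. Sun and F. Tian (\cite{JST}) proved these relations for finite order twists, when the representation is of symplectic type and its coefficient system is balanced.

This paper has two objectives. The first is to remove both hypotheses and to allow all algebraic Hecke characters. The second is to prove the further prediction that the resulting periods factor over the archimedean places, compatibly with base change.

Let $\Rk$ be a number field with adele ring $\BA$, and let $\CE_\Rk$ be the set of embeddings $\iota\colon\Rk\to\BC$. Write $\Rk^+$ for the largest totally real subfield of $\Rk$, and $\Rk_0$ for the largest subfield that is totally real or CM. Put
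\[
\RK:=\Rk\ \text{ if $\Rk$ contains a CM field},\qquad \RK:=\Rk(\sqrt{-1})\ \text{ otherwise}.
\]
A \emph{cyclic tower} over $\Rk$ is a field reached from $\Rk$ by finitely many cyclic extensions. A field used as a subscript indicates base change.

Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_N(\BA)$, $N\geq2$. We assume that $N$ is even if $\RK\neq\Rk$. The only critical values lost in this way are those with $N$ odd and $\Rk$ totally real. Put $\pi:=\Pi\otimes|\det|^{(1-N)/2}$. There are integers $a_1^\iota>\dots>a_N^\iota$ such that the Langlands parameter of $\pi$ at the place of $\iota$ restricts on $\BC^\times$ to
\[
\bigoplus_{i=1}^N \iota^{a_i^\iota}\,\bar\iota^{\,a^{\bar\iota}_{N+1-i}}.
\]
We call the differences $a_i^\iota-a_{i+1}^\iota$ the \emph{gaps} of $\Pi$. An algebraic Hecke character $\chi$ of $\Rk$ has $\chi_\infty=\eps\cdot\prod_\iota\iota^{\chi^\iota}$, where $\chi^\iota\in\BZ$ and $\eps$ is a quadratic character, called the \emph{sign} of $\chi$. We regard $\eps$ as a family of numbers $\eps_v=\pm1$ indexed by the real places. Put
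\[
L(\pi\otimes\chi):=L\big(\tfrac{1-N}2,\Pi_f\otimes\chi_f\big),\qquad r_\iota:=\#\{i\mid a_i^\iota+\chi^\iota\geq1\}.
\]
This value is critical if and only if $r_\iota+r_{\bar\iota}=N$ for all $\iota$. We then say that $\chi$ is \emph{critical, of signature} $r=(r_\iota)$. Since $\chi$ may absorb integral powers of the norm, every critical value of every twist has this form. In general, a \emph{signature} for $\Rk$ is a function $r\colon\CE_\Rk\to\{0,\dots,N\}$ that depends only on $\iota|_{\Rk_0}$ and satisfies $r_\iota+r_{\bar\iota}=N$. For $\sigma\in\Aut(\BC)$ we put $(\s r)_{\sigma\circ\iota}:=r_\iota$.

The motive of $\chi$ has a period $p_\iota(\chi)\in\BC^\times$ at each $\iota$ (Section \ref{sec:periods}). We put $p(\chi)^r:=\prod_\iota p_\iota(\chi)^{r_\iota}$. Consider the following two conditions.
\begin{itemize}
\item[(S)] The Galois closure of $\Rk/\Rk^+$ is solvable.
\item[(N)] Every signature for $\RK$ is the signature of a critical character $\xi$ of $\RK$ with $L(\pi_\RK\otimes\xi)\neq0$.
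\end{itemize}
Our main results are the following.

\begin{thm}[Period Relations]\label{thm:A}
Assume {\rm(S)} or {\rm(N)}. There are nonzero complex numbers $\Omega_{r,\eps}(\Pi')$, indexed by the signatures $r$, the signs $\eps$ and the $\Aut(\BC)$-conjugates $\Pi'$ of $\Pi$, such that
\begin{equation}\label{eq:A}
\sigma\left(\frac{L(\frac{1-N}2,\Pi_f\otimes\chi_f)}{p(\chi)^r\cdot\Omega_{r,\eps}(\Pi)}\right)
=\frac{L(\frac{1-N}2,\s\Pi_f\otimes\s\chi_f)}{p(\s\chi)^{\s r}\cdot\Omega_{\s r,\eps}(\s\Pi)}
\end{equation}
for every $\sigma\in\Aut(\BC)$ and every critical character $\chi$ of signature $r$ and sign $\eps$. In particular, the number in parentheses lies in the rationality field $\BQ(\Pi,\chi)$.
\end{thm}

\begin{thm}[Local Periods]\label{thm:B}
Assume {\rm(S)}, or that all gaps of $\Pi$ are at least $3$. There are nonzero complex numbers $\Omega_{\iota,j}$ $(\iota\in\CE_\Rk,\ 0\leq j\leq N)$ and $\omega_v$ $(v$ a real place of $\Rk)$, depending only on $\Pi$, with the following property. For every cyclic tower $E/\Rk$ and every character $\chi$ of $E$ that is critical for $\pi_E$, of signature $r$ and sign $\eps$,
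\begin{equation}\label{eq:B}
L(\pi_E\otimes\chi)\in\Qb\cdot p(\chi)^r\cdot\prod_{\iota\in\CE_E}\Omega_{\iota|_\Rk,\,r_\iota}\cdot\prod_{u\text{ real place of }E}\omega_{u|_\Rk}^{\,\eps_u}.
\end{equation}
\end{thm}

For $N=2n$, the balanced condition of \cite{JST} says that $r_\iota=n$ for all $\iota$.

\begin{cor}[Artin Twists]\label{cor}
Let $\Pi$ be as in Theorem \ref{thm:B}, with $N=2n$. There are nonzero complex numbers $c_v^\pm$ ($v$ real) and $c_v$ ($v$ complex) such that
\[
L(\tfrac12+j,\Pi_f\otimes\rho)\in\Qb\cdot(2\pi\mathrm i)^{jn[\Rk:\BQ]\dim\rho}\prod_{v\ \mathrm{real}}(c_v^+)^{d_v^+}(c_v^-)^{d_v^-}\prod_{v\ \mathrm{complex}}c_v^{\dim\rho}
\]
for every balanced critical place $\frac12+j$ of $\Pi$ and every Artin representation $\rho$ that is a sum of representations induced from characters of cyclic towers, for instance every $\rho$ with nilpotent image. Here $d_v^\pm$ is the multiplicity of $\pm(-1)^j$ as an eigenvalue of complex conjugation at $v$ on $\rho$.
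\end{cor}

We add several remarks.

\begin{rk}
Condition (S) allows any mixture of real and complex places. It holds for all extensions of degree at most $4$ of totally real or CM fields. Condition (N) holds over every number field if all gaps are at least $2$, that is, if the coefficient system has regular highest weight (Lemma \ref{lem:crit}). It also holds whenever $N=2$, by D. Rohrlich's theorem \cite{Ro89} and Lemma \ref{lem:KS}. Thus Theorem \ref{thm:A} is unconditional for $\GL_2$.
\end{rk}

\begin{rk}
For representations of symplectic type, the study of these values through Shalika models was begun in \cite{AG94} and \cite{GR14}. The theorem of \cite{JST} was extended by Jiang, D. Liu, Sun and Tian (\cite{JLST}) to balanced algebraic Hecke characters, with a reciprocity law for those $\sigma$ that preserve symplectic type. The rationality field in both papers involves the similitude character, which is absent from Theorem \ref{thm:A}. If $r$ is balanced and $\chi=\chi_0|\cdot|^j$ with $\chi_0$ of finite order, then $p(\chi)^r$ may be replaced by $(2\pi\mathrm i)^{jn[\Rk:\BQ]}\mathcal G(\chi_0)^n$, where $\mathcal G$ is the Gauss sum. So \eqref{eq:A} has the shape found in \cite{JST}.
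\end{rk}

\begin{rk}
In unbalanced signatures the Gauss sum is no longer the right factor. Let $\Rk$ be imaginary quadratic and let $\chi$ be anticyclotomic of finite order. Then $\Gal(\Qb/\Rk\BQ(\chi))$ fixes $\mathcal G(\chi)$, but acts on $p(\chi)^r$ through $\chi^{\pm(r_\iota-r_{\bar\iota})}$.
\end{rk}

\begin{rk}
Without symplectic type, the method of pairing $\Pi$ with an Eisenstein class is due to J. Mahnkopf (\cite{Ma05}). It is developed in \cite{GS20}, \cite{GL21}, \cite{LLS24} and \cite{RS24}, among others. To isolate a single standard $L$-value by this method, one assumes regularity of the weight or the non-vanishing of auxiliary central values. Our use of cross ratios of isobaric sums with equal archimedean components, and of CM representations as a standard of comparison, follows S.-Y. Chen (\cite{Ch22}), whose results also require regularity.
\end{rk}

\begin{rk}
For characters $\rho$, Corollary \ref{cor} factors the periods attached to the various signs over the real places. For Hilbert modular forms this is a conjecture of Shimura, treated by M. Harris (\cite{Ha93}) and H. Yoshida (\cite{Yo95}). For conjugate self-dual representations over CM fields, a factorization of the periods on unitary groups is given in \cite{Fa26}.
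\end{rk}

\begin{rk}
One expects both theorems to hold for every $\Rk$ and every weight, and we do not prove this. If (S) fails and some gap equals $1$, then (N) is a case of the open problem of finding a twist with nonzero central value. In that range the results of \cite{JST} and \cite{JLST} are not superseded. Nor do we identify our periods with those of a motive.
\end{rk}

The proof compares $\pi$ with a representation $\pi_0$ that has the same archimedean component and is built from Hecke characters. For $\pi_0$ the assertions follow from H.-U. Kufner's proof \cite{Ku24} of Deligne's conjecture for Hecke characters. We enlarge $\pi$ and $\pi_0$ on one side, and $\chi$ on the other, to isobaric sums on $\GL_{m+1}\times\GL_m$. This needs two ingredients. Theorem \ref{thm:RS} is a reciprocity law for Rankin--Selberg values in which both factors may be Eisenstein and non-tempered. Theorem \ref{thm:NV} deals with the gaps equal to $1$, which force the auxiliary values to be central. We cannot make such a value nonzero with a character twist. We can do so with a cusp form of large rank, and all but one of its exponents can be placed so far away that they create no further central values.

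Section \ref{sec:prelim} collects the preliminaries, and Section \ref{sec:two} states the two ingredients. The main results are deduced from them in Section \ref{sec:main}. The ingredients are proved in Sections \ref{sec:RS} and \ref{sec:NV}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Blocks and nested sums}

A \emph{block} of rank $m$ is a cuspidal automorphic representation $\beta$ of $\GL_m(\BA)$ such that $\beta\otimes|\det|^{(m-1)/2}$ is regular algebraic. The blocks of rank one are the algebraic Hecke characters. A block has $m$ distinct integer \emph{exponents} at each $\iota$. We recall the following from \cite[Theorem 3.13, Lemma 4.9]{Cl90}.

There is an integer $w$, the \emph{weight}, such that $a\mapsto w-a$ maps the exponents at $\iota$ to those at $\bar\iota$, and $\beta\otimes|\det|^{-w/2}$ is unitary. We call $w-a$ the \emph{partner} of $a$. For $\sigma\in\Aut(\BC)$ there is a block $\s\beta$ whose Satake parameters are the $\sigma$-conjugates of those of $\beta$. It has weight $w$, and its exponents at $\sigma\circ\iota$ are those of $\beta$ at $\iota$. The stabilizer of $\beta$ in $\Aut(\BC)$ is the group fixing a number field.

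Applying purity to all $\s\beta$, one sees that all conjugates of complex conjugation act in the same way on the exponents. Hence the exponents depend only on $\iota|_{\Rk_0}$. We call $\beta$ \emph{tempered} if its unitary twist is tempered at almost all places.

\begin{defn}
A \emph{nested sum} of rank $m$ is an isobaric sum $A$ of blocks, of total rank $m$, whose exponents at each $\iota$ are distinct, say $a_1^\iota>\dots>a_m^\iota$, and for which the partner of $a_i^\iota$ is $a_{m+1-i}^{\bar\iota}$. It is \emph{pure} if all its blocks have the same weight.
\end{defn}

Subsums, $\Aut(\BC)$-conjugates and cyclic base changes of nested sums are nested. No block of $A$ is a twist of another by a power of $|\det|$, because passing to partners reverses the order.

Suppose that $\Rk$ has a real place $v$. Then at most one block has odd rank. If $m$ is odd, the parameter of $A_v$ has a unique one-dimensional summand $x\mapsto x^a\eps_v(x)$. These $\eps_v$ form the \emph{sign} $\eps(A)$. In all cases $A_\infty$ is determined by the exponents and the sign. The sign of a Hecke character is unchanged by $\Aut(\BC)$.

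\subsection{Critical values}

We write $L(A\times B)$ for the value at $s=0$ of the finite part of the Rankin--Selberg $L$-function. Critical characters and their signatures are defined for a pure nested sum as in the Introduction.

\begin{lemma}\label{lem:crit}
Let $\pi$ be a pure nested sum of rank $N$, weight $w$ and exponents $a_i^\iota$.
\begin{enumerate}
\item If $\beta$ is a block of weight at least $2-w$, or a critical character of weight different from $1-w$, then $L(\pi\times\beta)\neq0$.
\item Suppose that $\RK=\Rk$. Let $r$ be a signature and $e\geq1$. A critical character of signature $r$ and weight $e-w$ exists if and only if $a^\iota_{r_\iota}-a^\iota_{r_\iota+1}\geq e$ whenever $0<r_\iota<N$. Its exponents can then be taken at most $\max|a_i^\iota|+|w|+e$ in absolute value. The same criterion holds for the weight $2-e-w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from the non-vanishing of unitary Rankin--Selberg $L$-functions on $\mathrm{Re}(s)\geq1$ (\cite{Sha81}) and the functional equation. In the second, the conditions at $\iota$ and $\bar\iota$ on the exponent $x$ at $\iota$ amount to $a^\iota_{r_\iota}+x\geq e$ and $a^\iota_{r_\iota+1}+x\leq0$. For the weight $2-e-w$ the two bounds are $1$ and $1-e$. Choose $x$ along a CM type of $\Rk_0$. By Weil's theorem, the resulting infinity type is that of a Hecke character.
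\end{proof}

\subsection{Periods of Hecke characters}\label{sec:periods}

Let $\chi$ be an algebraic Hecke character with values in a number field $T\subset\BC$. Let $M(\chi)$ be its motive, of rank one over $\Rk$ with coefficients in $T$ (\cite{Sc88}). Choose a $\Rk\otimes T$-basis $\delta$ of the de Rham realization. Choose $T$-bases $e_\iota$ of the Betti realizations such that $F_\infty e_\iota=e_{\bar\iota}$ for all non-real $\iota$. The comparison isomorphism sends $e_\iota$ to $p_\iota\delta$ with $p_\iota\in(T\otimes\BC)^\times$. We write $p_\iota(\s\chi)$ for the component of $p_\iota$ at $\sigma|_T$.

We make these choices once for each $\Aut(\BC)$-orbit, with $T=\BQ(\chi)$. Let $r$ be a signature. Since $(\s r)_\iota+(\s r)_{\bar\iota}$ is independent of $\sigma$, any other choice multiplies $p(\s\chi)^{\s r}$ by $\sigma(c)$, for some $c\in\Qb^\times$ independent of $\sigma$. So the choices do not affect our statements. Modulo $\Qb^\times$, the period $p_\iota(\chi)$ is multiplicative in $\chi$, trivial for $\chi$ of finite order, and unchanged by base change.

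\subsection{Monomial sums}

A \emph{monomial sum} is a pure nested sum $\boxplus_i\AI_{\RK/\Rk}(\theta_i)$, where the $\theta_i$ are algebraic Hecke characters of $\RK$ and $\AI$ is automorphic induction.

Let integers $a_1^\iota>\dots>a_m^\iota$ be given, depending only on $\iota|_{\Rk_0}$, with $a_i^\iota+a^{\bar\iota}_{m+1-i}$ constant, and with $m$ even if $\RK\neq\Rk$. Then there is a monomial sum with these exponents. If $\RK=\Rk$, let $\theta_i$ have exponents $a_i^\iota$ along a CM type. If $\RK\neq\Rk$, let $\theta_i$ ($i\leq m/2$) have exponents $a_i^\iota$ at the embeddings with $\sqrt{-1}\mapsto\mathrm i$. We remain free to twist each $\theta_i$ by a character of finite order.

An algebraic Hecke character $\theta$ of $\RK$ is called \emph{critical} if $\Phi:=\{\iota\mid\theta^\iota\geq1\}$ contains exactly one embedding for each place.

\begin{lemma}\label{lem:Ku}
Let $\pi_0$ be a monomial sum, and let $\chi$ be critical for $\pi_0$, of signature $r$ and sign $\eps$. Then
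\[
\sigma\big(L(\pi_0\otimes\chi)/p(\chi)^r\big)=c\cdot L(\s\pi_0\otimes\s\chi)/p(\s\chi)^{\s r},
\]
where $c\in\BC^\times$ depends only on $\sigma,\pi_0,r$ and $\eps$.
\end{lemma}

\begin{proof}
Let $\theta$ be a critical character of $\RK$. Deligne's conjecture holds for $\mathrm{Res}_{\RK/\BQ}M(\theta)$, by \cite{Bl86} for CM fields and by \cite{Ku24} in general (see also \cite{JLS25}). That is, $L(0,\theta_f)/c^+(\theta)$ is $\Aut(\BC)$-equivariant.

We compute $c^+$. The $F_\infty$-invariants have the basis $e_\iota+e_{\bar\iota}$, indexed by the places. The quotient $M_{\mathrm{dR}}/F^0$ is generated by $\delta$ over a factor of the algebra $\RK\otimes T$. Hence $c^+(\theta)=p(\theta)^\Phi/\Delta$, where $\Delta$ is the determinant of the embeddings in $\Phi$, ordered by their places, on a $T$-basis of that factor. The automorphism $\sigma$ carries $\Delta$ to the corresponding determinant for $\s\theta$, up to a permutation of the places. Therefore
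\begin{equation}\label{eq:Ku}
\sigma\big(L(0,\theta_f)/p(\theta)^\Phi\big)=\pm L(0,\s\theta_f)/p(\s\theta)^{\sigma\circ\Phi},
\end{equation}
with a sign depending only on $\sigma$ and $\Phi$.

Now $L(\pi_0\otimes\chi)$ is the product of the values attached to the critical characters $\theta_i\chi_\RK$. Their types $\Phi_i$ are determined by $\pi_0$ and $r$, and together they contain $r_\iota$ embeddings above each $\iota$. On $M(\theta_i)\otimes M(\chi)_\RK$ we use the tensor products of the chosen bases. Above a real place $v$, the condition on $F_\infty$ multiplies one basis vector by $\eps_v$. The product of the identities \eqref{eq:Ku} now gives the lemma.
\end{proof}

\begin{lemma}\label{lem:KS}
Let $\theta_1,\dots,\theta_t$ be critical characters of $\RK$, let $v$ be a place above a prime $\ell$, and let $Y\subset\BC$ be finite. There is a finite order character $\phi$, unramified above $\ell$, such that $\phi(\varpi_v)\notin Y$ and $L(0,(\theta_i\phi)_f)\neq0$ for all $i$.
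\end{lemma}

\begin{proof}
Let $p\neq\ell$ split completely in $\RK$, and identify $\BC$ with $\BC_p$. Let $\mathcal G\cong\BZ_p^d$ be the Galois group of the compositum of the $\BZ_p$-extensions of $\RK$. The $p$-adic interpolation theorem of G. Kings and J. Sprang (\cite{KS25}) gives a bounded measure $\mu_i$ on $\mathcal G$ with the following property. Let $\phi$ be an algebraic Hecke character whose $p$-adic avatar factors through $\mathcal G$, such that $\theta_i\phi$ is critical of the same type as $\theta_i$. Then $\int\phi\,d\mu_i$ is $L(0,(\theta_i\phi)_f)$ times a nonzero constant and finitely many factors of Euler type.

Take for $\phi$ a large and sufficiently divisible power of a character with exponent $1$ on the type of $\theta_i$ and $0$ elsewhere. Then $\theta_i\phi$ has large weight, so neither the $L$-value nor the Euler factors vanish. Hence $\mu_i\neq0$.

The Frobenius element at $v$ is nontrivial in $\mathcal G$, and the bounded measures form a domain. So $\prod_i\mu_i\cdot\prod_{y\in Y}([\mathrm{Frob}_v]-y)$ is a nonzero measure. It is therefore nonzero on some character of finite order.
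\end{proof}

\section{Two Auxiliary Theorems}\label{sec:two}

\subsection{Rankin--Selberg values of two Eisenstein representations}

Let $A$ and $B$ be nested sums of ranks $m+1$ and $m$, with exponents $a_i^\iota$ and $b_j^\iota$. Assume that $m$ is odd if $\Rk$ has a real place. We say that $A$ and $B$ \emph{interlace} if for all $\iota,i,j$,
\[
a_i^\iota+b_j^\iota\geq1\iff i+j\leq m+1.
\]
Equivalently, the \emph{cuts} $\frac12-a_i^\iota$ alternate with the $b_j^\iota$ on the real line.

Let $v$ be a finite place where $A$ and $B$ are unramified. We say that they are \emph{separated at $v$} if for every block $\beta$ of $A$, neither the Satake multiset of $\beta_v$ nor that of $\beta_v\otimes|\det|^{-1}$ is contained in the Satake multiset of $B_v^\vee$. In that case $L(A\times B)$ is finite.

\begin{thm}[Reciprocity]\label{thm:RS}
Suppose that $A$ and $B$ interlace and are separated at some place. Then for every $\sigma\in\Aut(\BC)$,
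\[
\sigma\big(L(A\times B)\big)=c_1(\sigma,A,\eps(B))\cdot c_2(\sigma,A_\infty,B)\cdot L(\s A\times\s B),
\]
where $c_1$ and $c_2$ are nonzero and depend only on the indicated data.
\end{thm}

\subsection{Non-vanishing of central values}

\begin{thm}[Non-vanishing]\label{thm:NV}
Assume {\rm(S)}. Let $\pi_1,\dots,\pi_t$ be unitary cuspidal automorphic representations of general linear groups over $\Rk$, and let $R>0$. There is a tempered block $\Theta$ over $\Rk$, of odd rank, weight $0$ and trivial sign, such that
\begin{enumerate}
\item its exponents at $\iota$ depend only on $\iota|_{\Rk^+}$, are symmetric about $0$, and are at least $R$ apart;
\item $L(\frac12,\pi_i\times\Theta)\neq0$ for all $i$.
\end{enumerate}
\end{thm}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:main}

\subsection{Cross ratios}

In this subsection $\pi$ and $\pi'$ are pure nested sums of rank $N\geq2$ and weight $w$, with the same exponents $a_i^\iota$. As always, $N$ is even if $\RK\neq\Rk$. Fix an integer $C\geq\max|a_i^\iota|+|w|+3$. The \emph{position} of an integer $x$ at $\iota$ is $\#\{i\mid a_i^\iota+x\geq1\}$.

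A \emph{frame} is a family of finite sets $\Lambda_\iota=-\Lambda_\iota\subset\BZ\setminus\{0\}$, of the same cardinality and depending only on $\iota|_{\Rk^+}$, such that the points of $\Lambda_\iota\cup\{0\}$ are at least $10C$ apart. It may be empty. A block is \emph{safe} if it is tempered and its weight is $1-w$ or at least $3-w$.

\begin{defn}
A nested sum $B$ is \emph{sparse}, with frame $\Lambda$ and positions $J=(J_\iota)$, if the following hold.
\begin{enumerate}
\item At each $\iota$, it has exactly one exponent within $C$ of each point of $\Lambda_\iota$. Its other exponents lie in $[-C,C]$ and have distinct positions, which form the set $J_\iota$.
\item $J_{\bar\iota}=N-J_\iota$, and $J_\iota=\{N/2\}$ if $\RK\neq\Rk$.
\item All blocks of $B$ are safe, with the possible exception of one character.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:cross}
Assume {\rm(S)}, or assume that every signature for $\RK$ is the signature of a character $\xi$ with exponents in $[-C,C]$ and $L(\pi_\RK\otimes\xi)L(\pi'_\RK\otimes\xi)\neq0$. Let $B$ and $B'$ be sparse, with the same frame, positions and sign. Suppose that the four values in
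\[
\frac{L(\pi\times B)\,L(\pi'\times B')}{L(\pi\times B')\,L(\pi'\times B)}
\]
are nonzero. Then for every $\sigma\in\Aut(\BC)$ the four values attached to $\s\pi,\s\pi',\s B,\s B'$ are nonzero, and $\sigma$ maps the first cross ratio to the second.
\end{prop}

\begin{proof}
\emph{Step 1: filling the remaining positions.}
Choose signatures $r^1,\dots,r^s$ for $\RK$ such that for each $\iota\in\CE_\Rk$ the numbers $r^j_{\iota'}$, with $\iota'$ above $\iota$, run once through $\{0,\dots,N\}\setminus J_\iota$. If $\RK=\Rk$, choose them along a CM type. If $\RK\neq\Rk$, take $s=N/2$ and let $r^j_{\iota'}$ be $j-1$ or $N+1-j$ according to the value of $\iota'(\sqrt{-1})$.

Under (S), let $\xi_j$ have signature $r^j$, weight $1-w$ and exponents in $[-C,C]$ (Lemma \ref{lem:crit}). Apply Theorem \ref{thm:NV} to the unitary twists of the cuspidal constituents of $\AI_{\RK/\Rk}(\pi_\RK\otimes\xi_j)$ and $\AI_{\RK/\Rk}(\pi'_\RK\otimes\xi_j)$. This gives a block $\Theta_j$. We do so for one $j$ after another, with $R$ so large that $\Lambda$ and the nonzero exponents of all the $\Theta_j$ are disjoint and together form a frame $\Lambda'$.

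Under the other hypothesis, take $\Theta_j=1$ and $\Lambda'=\Lambda$, and let $\xi_j$ be the given character of signature $r^j$. By Lemma \ref{lem:crit} we may assume that its weight is $1-w$ or $2-w$.

In both cases put
\[
B_1:=\boxplus_j\AI_{\RK/\Rk}(\xi_j\otimes\Theta_{j,\RK}),\qquad \tilde B:=B\boxplus B_1,\qquad\tilde B':=B'\boxplus B_1.
\]
Then $L(\pi\times B_1)L(\pi'\times B_1)\neq0$. An exponent near $\lambda\in\Lambda'_\iota$ has its partner near $-\lambda$, and an exponent in $[-C,C]$ of position $j$ has a partner of position $N-j$. So $\tilde B$ and $\tilde B'$ are nested. They have the same sign and the same rank, which is congruent to $N+1$ modulo $2$. Each position is taken by exactly one of their exponents in $[-C,C]$.

Near each point of $\Lambda'_\iota$ there is one exponent, except that there are two near the points of $\Lambda'_\iota\setminus\Lambda_\iota$ when $\RK\neq\Rk$. Such a pair $b<b'$ has weight $1-w$. It satisfies $b'-b\geq2$, since the positions of the two exponents of $\xi_j$ differ by at least $2$.

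\emph{Step 2: enlarging $\pi$ and $\pi'$.}
Let $M_\iota$ consist of the numbers $\lambda+5C$, for $\lambda\geq0$ in $\Lambda'_\iota\cup\{0\}$, and of the smaller member $b$ of each positive pair. Let $D$ be a monomial sum of weight $w+1$ with exponents $-\mu$ and $w+1+\mu$ for $\mu\in M_\iota$. Then $\pi\boxplus D$ and $\pi'\boxplus D$ are nested, and have the same archimedean component.

The cuts of $D$ are $\mu+\frac12$ and $-\mu-w-\frac12$. For a pair $b<b'$ we have
\[
b<b+\tfrac12<b',\qquad 1-w-b'<-b-w-\tfrac12<1-w-b.
\]
The other cuts of $D$ lie between or beyond the points of $\Lambda'_\iota\cup\{0\}$, one in each interval. Hence $\pi\boxplus D$ and $\pi'\boxplus D$ interlace with both $\tilde B$ and $\tilde B'$.

\emph{Step 3: separation.}
Let $v$ be a place where everything is unramified, with residue cardinality $q$. Let $x$ be a Satake eigenvalue of $\pi$ or $\pi'$, and let $y$ be one of a tempered block of weight $w'$. By \cite{JS81}, $|xy|=q^{\vartheta-(w+w')/2}$ with $|\vartheta|<\frac12$. So $xy\in\{1,q^{-1}\}$ forces $w+w'\in\{0,2\}$. This does not happen for a safe block.

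Let $\theta$ be a block of rank one of $\pi$ or $\pi'$, and let $\chi$ be the exceptional character of $B$ or $B'$. Then $\theta\chi$ is critical, so its unitary part has infinite order on the archimedean units. By Hecke's equidistribution theorem, $(\theta\chi)(\varpi_v)\notin\{1,q^{-1}\}$ for all $v$ outside a set of density zero. Fix $v$ outside these finitely many sets.

Twist each $\xi_j$ of weight $2-w$ by a finite order character so that it produces no coincidence $xy\in\{1,q^{-1}\}$ at $v$. By Lemma \ref{lem:crit}, this preserves the conclusions of Step 1. Now at most one eigenvalue of $\tilde B$ takes part in a coincidence, and none does with a block of rank one. The same holds for $\tilde B'$. So the blocks of $\pi$ and $\pi'$ satisfy the separation condition.

Finally, by Lemma \ref{lem:KS}, we may twist the characters defining $D$ so that its blocks satisfy the separation condition, and $L(D\otimes\chi)\neq0$ for the exceptional characters $\chi$. All other blocks of $\tilde B$ and $\tilde B'$ have weight at least $1-w$. Hence $L(D\times\tilde B)L(D\times\tilde B')\neq0$ by Lemma \ref{lem:crit}.

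\emph{Step 4: conclusion.}
We apply Theorem \ref{thm:RS} to the nonzero number
\[
L\big((\pi\boxplus D)\times\tilde B\big)=L(\pi\times B)\,L(\pi\times B_1)\,L(D\times\tilde B)
\]
and to its three analogues. The conjugate values are then nonzero. In the cross ratio, the constants $c_1,c_2$ and all factors involving $B_1$ or $D$ cancel.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Put $\mathcal L(\pi,\chi):=L(\pi\otimes\chi)/p(\chi)^r$. Let $\chi,\chi'$ have signature $r$ and sign $\eps$, and suppose that $\mathcal L(\pi,\chi)\mathcal L(\pi,\chi')\neq0$. By Lemma \ref{lem:KS} there is a monomial sum $\pi_0$, with the exponents of $\pi$, such that $L(\pi_0\otimes\chi)L(\pi_0\otimes\chi')\neq0$. Under (N) we also arrange that $L(\pi_{0,\RK}\otimes\xi)\neq0$ for the finitely many characters $\xi$ provided by (N).

Take $C$ large and apply Proposition \ref{prop:cross} to $\pi,\pi_0$, $B=\chi$ and $B'=\chi'$. With Lemma \ref{lem:Ku} this gives
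\begin{equation}\label{eq:ratio}
\mathcal L(\s\pi,\s\chi)\neq0\qquad\text{and}\qquad
\sigma\left(\frac{\mathcal L(\pi,\chi')}{\mathcal L(\pi,\chi)}\right)=\frac{\mathcal L(\s\pi,\s\chi')}{\mathcal L(\s\pi,\s\chi)}.
\end{equation}
The same argument applies to $\pi_\RK$ over $\RK$, and shows that (N) passes to $\s\pi$. So we may also use \eqref{eq:ratio} for $\s\pi$ and $\sigma^{-1}$. Hence $\mathcal L(\pi,\chi)=0$ if and only if $\mathcal L(\s\pi,\s\chi)=0$.

If all values of signature $r$ and sign $\eps$ vanish, we take the period to be $1$ on the orbit of $(\pi,r,\eps)$. Otherwise \eqref{eq:ratio} shows that they span a $\Qb$-line $V(\pi,r,\eps)\subset\BC$. It also shows that $\mathcal L(\pi,\chi)\mapsto\mathcal L(\s\pi,\s\chi)$ extends to a $\sigma$-linear bijection $V(\pi,r,\eps)\to V(\s\pi,\s r,\eps)$. These bijections are compatible with composition.

The stabilizer of $(\pi,r)$ thus acts semilinearly on $V(\pi,r,\eps)$, through an open subgroup of $\Gal(\Qb/\BQ)$, and every vector has an open stabilizer. By Hilbert's Theorem 90 there is a nonzero fixed vector $\Omega_{r,\eps}(\Pi)$. Let $\Omega_{\s r,\eps}(\s\Pi)$ be its image under the bijection attached to $\sigma$. Then \eqref{eq:A} holds. \qed

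\subsection{Proof of Theorem \ref{thm:B}}

We work in the $\BQ$-vector space $\mathbb V:=\BC^\times/\Qb^\times$, written additively. Each pair $(E,\chi)$ with $L(\pi_E\otimes\chi)\neq0$ turns \eqref{eq:B} into a linear equation with integer coefficients in finitely many unknowns from $\mathbb V$. Such a system is solvable as soon as all its finite subsystems are. So we fix finitely many pairs $(E,\chi)$, and a tower of cyclic extensions of prime degree leading to each $E$.

Assume (S), which is inherited by cyclic towers. Theorem \ref{thm:A} and \eqref{eq:Ku} have the following consequence, over any cyclic tower that contains a CM field.
\begin{itemize}
\item[$(\ast)$] If $\beta$ is a block, $\theta$ is critical for $\beta$ and $\phi$ has finite order, then $L(\beta\otimes\theta)$ and $L(\beta\otimes\theta\phi)$ have the same class in $\mathbb V$, provided both are nonzero.
\end{itemize}

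\emph{Step 1: the functions $R_E$.}
Choose a solvable Galois extension $\tilde E/\Rk$ containing $\sqrt{-1}$ and the fixed towers. We require that for each field in these towers, and each pair of its real places, $\tilde E$ contain a quadratic extension in which exactly these two places become complex. Let $\mathcal F$ be the set of cyclic towers over $\Rk$ inside $\tilde E$.

Choose a finite set $\mathcal X$ of critical characters of the fields in $\mathcal F$, in which every signature and sign over every field occurs. We require that over $\tilde E$ every signature occur with weight $1-w$. We also require that $\mathcal X$ be stable under conjugation by $\Gal(\tilde E/\Rk)$, under base change, and under twisting by characters of the groups $\Gal(\tilde E/E)$.

Fix a monomial sum $\pi_0=\boxplus\AI_{\RK/\Rk}(\theta_i)$ with the exponents of $\pi$. For each fixed pair $(E,\chi)$, Lemma \ref{lem:KS} lets us twist the characters that induce $\pi_{0,E}$ so as to obtain a sum $\pi_\chi$ with $L(\pi_\chi\otimes\chi)\neq0$. Let $C$ bound the exponents of all characters chosen so far.

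By Theorem \ref{thm:NV}, applied to constituents of automorphic inductions to $\Rk$, there is a block $\Theta$ with $L(\pi^*\times\xi\Theta_E)\neq0$. Here $\xi\in\mathcal X$ is any character of weight $1-w$, $E$ is its field, and $\pi^*$ is any of $\pi_E,\pi_{0,E},\pi_\chi$. Choose a second such block $\Theta'$. We arrange that the nonzero exponents of $\Theta$ and $\Theta'$ are disjoint and together form a frame. Let $\Gamma$ be a monomial sum over $\Rk$ with exponents $\lambda+|w|+2$, where $\lambda$ runs over the nonzero exponents of $\Theta$. Its blocks are safe.

For $X$ over $E$, let $[X]\in\mathbb V$ be the class of $L(\pi_E\times X)/L(\pi_{0,E}\times X)$. For $\xi\in\mathcal X$ of signature $r$ and sign $\eps$, put
\[
R_E(r,\eps):=\begin{cases}[\xi\Theta_E]-[\Gamma_E],&\text{if $\xi$ has weight $1-w$;}\\ [\xi],&\text{otherwise.}\end{cases}
\]
The sums $\xi\Theta_E$ in the first case and $\xi\boxplus\Gamma_E$ in the second are sparse with the same frame. So by Proposition \ref{prop:cross}, $R_E(r,\eps)$ does not depend on $\xi$.

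The functions $R_E$ are invariant under conjugation by $\Gal(\tilde E/\Rk)$. Let $E'/E$ be a cyclic extension in $\mathcal F$, and let $(r',\eps')$ be the pull-back of $(r,\eps)$. Then
\begin{equation}\label{eq:bc}
R_{E'}(r',\eps')=\sum_{\eta}R_E(r,\eps\eta_\infty),
\end{equation}
where $\eta$ runs over the characters of $\Gal(E'/E)$. Indeed $[X_{E'}]=\sum_\eta[X\otimes\eta]$, and $[\Gamma_E\otimes\eta]=[\Gamma_E]$ by $(\ast)$ over $\RK E$.

\emph{Step 2: dependence on the signature.}
A signature for $\tilde E$ has one coordinate in $\{0,\dots,N\}$ for each archimedean place of $\tilde E_0$. For each signature $x$ choose $\xi_x\in\mathcal X$ of weight $1-w$, and put $f(x):=[\xi_x\Theta_{\tilde E}]$ and $g(x):=[\xi_x\Theta'_{\tilde E}]$.

Let $x$ and $y$ differ in every coordinate, and let $x',y'$ be obtained by exchanging their values in one coordinate. Proposition \ref{prop:cross}, applied to $\xi_x\Theta_{\tilde E}\boxplus\xi_y\Theta'_{\tilde E}$ and $\xi_{x'}\Theta_{\tilde E}\boxplus\xi_{y'}\Theta'_{\tilde E}$, gives
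\[
f(x)-f(x')=g(y')-g(y).
\]
Since $N+1\geq3$, for any two choices of the other coordinates of $x$ there is one $y$ that serves for both. So the change in $f$ caused by changing one coordinate is independent of the other coordinates. Hence $R_{\tilde E}(r)=\sum_{\iota}h(\iota,r_\iota)$ for some $\mathbb V$-valued function $h$. Averaging over $\Gal(\tilde E/\Rk)$, we may assume that $h(\iota,j)$ depends only on $\iota|_\Rk$ and $j$. By \eqref{eq:bc}, for every totally imaginary $E\in\mathcal F$,
\begin{equation}\label{eq:h}
R_E(r)=\sum_{\iota\in\CE_E}h(\iota|_\Rk,r_\iota).
\end{equation}

\emph{Step 3: dependence on the sign.}
Let $E$ be a field in the fixed towers that has a real place. It has only one signature $r$. Apply \eqref{eq:bc} to a quadratic extension in which exactly two real places become complex. Displaying only the signs at these places, we get
\[
R_E(+,+)+R_E(-,-)=R_E(+,-)+R_E(-,+).
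\]
So $R_E(r,\eps)=c_E+\sum_u\eps_ud_u$ with $c_E,d_u\in\mathbb V$. Applying \eqref{eq:bc} to $E(\sqrt{-1})$ shows that $c_E$ is the right side of \eqref{eq:h}.

Let $E'/E$ be a step of degree $\ell$ in a fixed tower, and let $u'$ be a real place above $u$. Then $u$ splits completely. By Galois invariance, $d_{u'}$ is the same for all places above $u$. Comparing the coefficients of $\eps_u$ in \eqref{eq:bc} gives $\ell d_{u'}=\ell d_u$. Therefore $d_u=d_{u|_\Rk}$ in all cases.

\emph{Step 4: conclusion.}
Let $(E,\chi)$ be a fixed pair, of signature $r$ and sign $\eps$. By $(\ast)$ over $\RK E$, replacing $\pi_{0,E}$ by $\pi_\chi$ does not change $R_E(r,\eps)$. Apply Proposition \ref{prop:cross} to $\pi_E,\pi_\chi$, the sum $\chi\boxplus\Gamma_E$, and the sparse sum used to define $R_E(r,\eps)$. It shows that $L(\pi_E\otimes\chi)/L(\pi_\chi\otimes\chi)$ has class $R_E(r,\eps)$. By \eqref{eq:Ku},
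\[
L(\pi_\chi\otimes\chi)\in\Qb^\times\cdot p(\chi)^r\prod_{\iota\in\CE_E}q(\iota|_\Rk,r_\iota).
\]
Here $q(\iota,j)$ is the product of the periods $p_{\iota'}(\theta_i)$ over the pairs $(i,\iota')$ with $\iota'$ above $\iota$ and $\theta_i^{\iota'}\in\{a_1^\iota,\dots,a_j^\iota\}$. Thus $\Omega_{\iota,j}=h(\iota,j)+q(\iota,j)$ and $\omega_v=d_v$ solve the finite system in $\mathbb V$.

If instead all gaps are at least $3$, we choose $\mathcal X$ without characters of weight $1-w$, and take the $\xi_x$ of weight $3-w$. This is possible by Lemma \ref{lem:crit}, which also verifies the second hypothesis of Proposition \ref{prop:cross}. The argument above then applies with $\Theta=\Theta'=1$ and $\Gamma$ empty, and $(\ast)$ is needed only in rank one. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $\rho$ is induced from a character $\chi_0$ of a cyclic tower $E$. Apply Theorem \ref{thm:B} to $\chi=\chi_0|\cdot|^{j+n}$. We have $\sum_{u\mid v}\eps_u=(-1)^n(d_v^+-d_v^-)$, the sum being over real $u$. So we may take $c_v^\pm=(2\pi\mathrm i)^{n^2}\Omega_{\iota,n}\,\omega_v^{\pm(-1)^n}$ and $c_v=(2\pi\mathrm i)^{2n^2}\Omega_{\iota,n}\Omega_{\bar\iota,n}$, where $\iota$ induces $v$.
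\end{proof}

\section{Proof of Theorem \ref{thm:RS}}\label{sec:RS}

The Rankin--Selberg period of two Eisenstein series diverges; a regularization is given in \cite{IY15}. We instead remove the offending constant terms with a Hecke operator, in the spirit of \cite{LV07}. Rationality then follows from an argument of Manin--Drinfeld type.

\subsection{Eisenstein cohomology}

Let $C_n$ be the identity component of the standard maximal compact subgroup of $\GL_n(\Rk_\infty)$. Put
\[
X_n:=\GL_n(\Rk)\backslash\GL_n(\BA)/\BR_+^\times C_n,\qquad
b_n:=\sum_{v\ \mathrm{real}}\lfloor n^2/4\rfloor+\sum_{v\ \mathrm{complex}}n(n-1)/2 .
\]
Let $\beta_1\boxplus\dots\boxplus\beta_t$ be a nested sum of rank $n$, ordered by decreasing weight. Let $\Xi$ be the normalized induced representation $\beta_1\times\dots\times\beta_t$, twisted by $|\det|^{\pm(n-1)/2}$.

Nestedness says that $\Xi_\infty$ is the irreducible generic cohomological representation with the given exponents and sign (\cite[Sections 1.1 and 2.1]{JLS24}). Let $F$ be its coefficient system. The continuous cohomology $\RH^q(\Xi_\infty)$ of $\BR_+^\times\backslash\GL_n(\Rk_\infty)^0$ with values in $\Xi_\infty\otimes F^\vee$ vanishes for $q<b_n$. As a module for $\pi_0(\Rk_\infty^\times)$, the space $\RH^{b_n}(\Xi_\infty)$ is the regular representation if $n$ is even. If $n$ is odd, it is the character given by the sign.

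A subscript $\Xi$ denotes the generalized eigenspace for the Hecke eigenvalues of $\Xi$ at almost all places.

\begin{lemma}\label{lem:eis}
\begin{enumerate}
\item The Eisenstein series and all intertwining operators are holomorphic at the point defining $\Xi$. The resulting map $\Eis$ on $\Xi$ has a nonzero Whittaker coefficient.
\item $\RH^q(X_n,F^\vee)_\Xi=0$ for $q<b_n$, and $\Eis$ induces $\RH^{b_n}(\Xi_\infty)\otimes\Xi_f\cong\RH^{b_n}(X_n,F^\vee)_\Xi$.
\item For every Borel--Serre boundary stratum $\partial_Q$, we have $\RH^q(\partial_Q,F^\vee)_\Xi=0$ for $q<b_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The point lies in the closed positive chamber, and no $\beta_i$ is a twist of another by a power of $|\det|$. So the rank one intertwining operators are holomorphic there (\cite{MW89}), and hence so are all the others and the Eisenstein series. The Whittaker coefficient is a product of nonzero Jacquet functionals, divided by the finite nonzero number $\prod_{i<j}L^S(1,\beta_i\times\beta_j^\vee)$ (\cite{Sha81}).

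(2) By Franke's theorem \cite{Fr98}, the cohomology is computed by automorphic forms. By \cite{JS81} and \cite[Theorem 1.4]{FS98}, their generalized $\Xi$-eigenspace is spanned by the derivatives of our Eisenstein series at the given point. The identity term of the constant term is separated from the other terms by its cuspidal datum. So this space is isomorphic to the representation induced from $(\bigotimes\beta_i)\otimes\BC[\mathfrak a]$, with the same twist. Here $\mathfrak a$ is the Lie algebra of the $\BQ$-split centre of the Levi subgroup, modulo that of $\GL_n$.

Apply Delorme's lemma (\cite[III.3.3]{BW00}). The cohomology $\RH^*(\mathfrak a,\BC[\mathfrak a])$ consists of the constants in degree $0$. So there is no cohomology below degree $b_n$, and in degree $b_n$ all of it comes from $\Xi$.

(3) Let the Levi subgroup of $Q$ be $\prod\GL_{n_j}$. The cohomology of $\partial_Q$ is induced from that of $\prod X_{n_j}$, with coefficients indexed by Kostant representatives $y$ and with degrees shifted by $\ell(y)$ (\cite[Chapter 4]{HR20}). By \cite{Fr98} and \cite{JS81}, a contribution to the $\Xi$-part arises from a distribution of the $\beta_i$ among the factors. Each factor receives a nested sum, so by (2) it contributes in degrees at least $b_{n_j}$.

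The infinitesimal character determines $y$. It is the shuffle that puts the exponents in order. Passing to partners exchanges the inversions of this shuffle at $\iota$ with its non-inversions at $\bar\iota$, among pairs of exponents from different factors. Hence $\ell(y)=\frac12[\Rk:\BQ]\sum_{i<j}n_in_j$. If $\Rk$ has a real place, at most one $n_j$ is odd. Therefore $\ell(y)+\sum_j b_{n_j}=b_n$.
\end{proof}

\subsection{Removing constant terms}

Write $G=\GL_{m+1}$, and embed $H=\GL_m$ in the upper left corner. Let $\Xi$ be attached to $A\otimes|\det|^{-m/2}$ and $\Xi'$ to $B\otimes|\det|^{(m-1)/2}$, with coefficient systems $F$ and $F'$. Their highest weights are $(a_i^\iota-m-1+i)_i$ and $(b_j^\iota+j-1)_j$. Interlacing is exactly the branching condition for a nonzero $H$-invariant functional $\lambda\colon F^\vee\otimes F'^\vee\to\BC$. The value $L(A\times B)$ is the finite part of $L(\frac12,\Xi\times\Xi')$.

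Suppose that $A$ and $B$ are separated at $v$. Consider the Satake parameters of $H(\Rk_v)$ that contain the multiset of $\beta_v\otimes|\det|^{(-m\pm1)/2}$, for some block $\beta$ of $A$ and some choice of sign. They form a closed subvariety, which does not contain the parameter of $\Xi_v'^\vee$. So there is an element $z$ of the spherical Hecke algebra of $H(\Rk_v)$ whose Satake transform $\hat z$ vanishes on this subvariety, but not at $\Xi_v'^\vee$. The element $\s z:=\sigma\circ z$ has the same properties for $\s A$ and $\s B$.

Let $\mathcal V$ be the set of proper nonzero subspaces of $\Rk_v^{m+1}$ that lie in $\Rk_v^m$ or contain the last basis vector $e_{m+1}$.

\begin{lemma}\label{lem:ct}
Let $u\in\Xi$ be spherical at $v$, and let $Q$ be the stabilizer of a subspace $V\subset\Rk^{m+1}$. The constant term of $\Eis(zu)$ along $Q$ vanishes at every $g\in G(\BA)$ with $g_v^{-1}V_v\in\mathcal V$.
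\end{lemma}

\begin{proof}
After translating by $G(\Rk)$, we may assume that $V$ is $\langle e_1,\dots,e_i\rangle$ or $\langle e_1,\dots,e_i,e_{m+1}\rangle$, and that $g\in g'H(\Rk_v)$ with $g'_v\in Q(\Rk_v)$. The function $h\mapsto\Eis(u)_Q(g'h)$ on $H(\Rk_v)$ is right spherical, and left invariant under the unipotent radical of $Q\cap H$. On such functions $z$ acts through its partial Satake transform, which lies in the spherical Hecke algebra of the Levi subgroup $\GL_i\times\GL_{m-i}$.

By Lemma \ref{lem:eis}(1), the constant term is a sum of Eisenstein series on the Levi subgroup of $Q$, indexed by the distributions of the blocks of $A$. Take the first form of $V$. Each term is an eigenfunction for the factor $\GL_i=\GL(V)$. On this factor $\delta_Q^{1/2}\delta_{Q\cap H}^{-1/2}=|\det|^{1/2}$. So the parameter of the eigenfunction is that of a nonempty subsum of $A$, twisted by $|\det|^{(-m+1)/2}$. By the choice of $\hat z$, the term is killed. For the second form of $V$, use the factor $\GL_{m-i}=\GL(\Rk^{m+1}/V)$, where the twist is $|\det|^{(-m-1)/2}$.
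\end{proof}

\subsection{The modular symbol}

Put $Y:=H(\Rk)\backslash H(\BA)/C_m$. It has dimension $b_{m+1}+b_m$ and maps to $X_{m+1}\times X_m$. Fix an invariant orientation.

Let $\kappa'$ be a cocycle that spans $\RH^{b_m}(\Xi'_\infty)$. By \cite[Theorem 1.6]{JLS24}, which extends Sun's theorem \cite{Su17} to all generic cohomological representations, the pairing
\[
\RH^{b_{m+1}}(\Xi_\infty)\otimes\RH^{b_m}(\Xi'_\infty)\to\BC
\]
defined by $\lambda$ and the normalized archimedean Rankin--Selberg integral at $\frac12$ is nonzero. By equivariance under $\pi_0(\Rk_\infty^\times)$, it is nonzero on exactly one eigenline of the first factor. The character of this line depends only on $m$ and $\eps(B)$. Let $\kappa$ be a cocycle that spans it. We choose $\kappa$ in the Whittaker model, depending only on $A_\infty$ and $\eps(B)$.

For $u\in\Xi_f$ and $u'\in\Xi'_f$, let $\phi_u=\Eis(\kappa\otimes u)$ and $\phi'_{u'}=\Eis(\kappa'\otimes u')$ be the associated closed differential forms. Make the same choices for $\s A$ and $\s B$. The automorphism $\sigma$ induces isomorphisms of the local systems, and hence of their cohomology. By Lemma \ref{lem:eis}(2) there are $\sigma$-linear equivariant bijections $u\mapsto u^\sigma$ and $u'\mapsto u'^\sigma$ with
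\begin{equation}\label{eq:class}
\sigma[\phi_u]=[\phi_{u^\sigma}],\qquad\sigma[\phi'_{u'}]=[\phi'_{u'^\sigma}].
\end{equation}
We normalize integrals over $Y$ by a rational Haar measure on $H(\BA_f)$.

\begin{prop}\label{prop:symbol}
Let $u$ be spherical at $v$. Then $\phi_{zu}$ is rapidly decreasing on $Y$, and
\[
\sigma\left(\int_Y\lambda(\phi_{zu}\wedge\phi'_{u'})\right)=\int_Y\s\lambda\big(\phi_{(zu)^\sigma}\wedge\phi'_{u'^\sigma}\big).
\]
\end{prop}

\begin{proof}
Take a neat level $U=U_vU^v$ that fixes $zu$. Let $\bar X$ be the Borel--Serre compactification of $X_{m+1}/U$ (\cite{BS73}). Its closed faces of codimension one are given by pairs $(V,g_f)$, where $V$ is a proper nonzero subspace of $\Rk^{m+1}$. Let $Z$ be the union of the faces with $g_v^{-1}V_v\in U_v\mathcal V$. It is stable under the Hecke correspondences away from $v$.

Cover $Z$ by its parts with $\dim V$ fixed. Each intersection of these parts is an open and closed, Hecke stable subset of a closed stratum $\overline{\partial_Q}$. By Lemma \ref{lem:eis}(3) and the Mayer--Vietoris spectral sequence, $\RH^q(Z,F^\vee)_\Xi=0$ for $q<b_{m+1}$. Hence
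\begin{equation}\label{eq:inj}
\RH^{b_{m+1}}(\bar X,Z;F^\vee)_\Xi\to\RH^{b_{m+1}}(\bar X,F^\vee)_\Xi\quad\text{is injective.}
\end{equation}

We describe the relative cohomology by differential forms. Near a boundary point take coordinates in which the faces are $t_1=0,\dots,t_l=0$. Let $t_Z$ be the product of those $t_i$ whose face lies in $Z$. Let $\mathcal C^\bullet$ be the complex of sheaves on $\bar X$ of smooth $F^\vee$-valued forms on the interior whose coefficients $f$ locally satisfy the following condition: for every partial derivative $\partial$ there is $c$ such that
\[
\partial f=O\big(t_Z^{\,d}\,(t_1\cdots t_l)^{-c}\big)\quad\text{for all }d.
\]
These sheaves are fine. At a point of $Z$ the complex is exact, by integration from $t_i=0$ in a coordinate that divides $t_Z$. At any other point the Poincar\'e lemma holds, by integration from interior values of the coordinates. So $\mathcal C^\bullet$ computes $\RH^*(\bar X,Z;F^\vee)$, and so does its subcomplex of forms that vanish near $Z$.

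By Lemma \ref{lem:ct}, the constant term of $\phi_{zu}$ vanishes along every face of $Z$. The approximation of automorphic forms by their constant terms (\cite[I.2.10]{MW95}) shows that $\phi_{zu}$ is a section of $\mathcal C^\bullet$. It defines a relative class, which is a Hecke eigenvector away from $v$ and the level. The same holds for $(zu)^\sigma=\s z\,u^\sigma$. By \eqref{eq:class}, and \eqref{eq:inj} for $\s A$, the automorphism $\sigma$ carries the first relative class to the second.

Now cut a Siegel set of $H$ into $m+1$ pieces, according to the place of $1$ among the diagonal entries $a_1,\dots,a_m$ of its split component. Each piece lies in a Siegel set of $G$, for the flag obtained by inserting $e_{m+1}$ into the sequence $e_1,\dots,e_m$. All members of this flag belong to $\mathcal V$, so all faces of the corresponding corner lie in $Z$. The product of their defining functions is $O(\min_i\min(a_i,a_i^{-1}))$. Consequently $Y\to\bar X\setminus Z$ is proper, and sections of $\mathcal C^\bullet$ pull back to rapidly decreasing forms on $Y$.

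Write $\phi_{zu}=\phi_0+d\phi_1$, where $\phi_0$ vanishes near $Z$ and $\phi_1$ is a section of $\mathcal C^\bullet$. The form $\phi'_{u'}$ has moderate growth. So by Stokes' theorem we may replace $\phi_{zu}$ by $\phi_0$ in the integral. The integral is therefore the Poincar\'e pairing of $[\phi'_{u'}]$ with the image of the relative class in $\RH_c^{b_{m+1}}(Y,F^\vee)$. This pairing commutes with $\sigma$.
\end{proof}

\subsection{End of the proof}

Fix a nontrivial character $\psi$ of $\Rk\backslash\BA$. With the archimedean Whittaker models fixed, the $\psi$-Whittaker coefficient of $\Eis$ attaches to $u\in\Xi_f$ a Whittaker function $W_u$ on $G(\BA_f)$. Define $W'_{u'}$ in the same way with $\psi^{-1}$.

By Lemma \ref{lem:ct}, the constant terms of $\Eis(zu)$ along the standard parabolic subgroups vanish on the adelic mirabolic subgroup. So on $H(\BA)$ this function has the same Fourier--Whittaker expansion as a cusp form. After inserting $|\det|^s$, the integral over $Y$ is entire in $s$, and it unfolds in the usual way for $\mathrm{Re}(s)$ large. At $s=0$ we get
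\begin{equation}\label{eq:unfold}
\int_Y\lambda(\phi_{zu}\wedge\phi'_{u'})=c_\infty\cdot L(A\times B)\cdot\Psi^\circ(W_{zu},W'_{u'}).
\end{equation}
Here $\Psi^\circ$ is the product over the finite places of the local integrals divided by the local $L$-factors. The constant $c_\infty$ depends only on $A_\infty$ and $B_\infty$. It is the product of the archimedean pairing of $\kappa$ with $\kappa'$ and the archimedean $L$-factor. The latter is finite, because by interlacing one of $a_i^\iota+b_j^\iota$ and $a^{\bar\iota}_{m+2-i}+b^{\bar\iota}_{m+1-j}$ is positive. So $c_\infty\neq0$.

We can choose $u,u'$ with $\Psi^\circ(W_{zu},W'_{u'})\neq0$. Indeed, at a finite place, $\Xi$ is induced from essentially square integrable representations. By \cite{JS81} and our ordering of the blocks, the exponent of a later factor exceeds that of an earlier one by less than $1$. Factors that are out of order are therefore not linked, and may be interchanged. So the local components of $\Xi$ and $\Xi'$ are standard modules. For these, the local integrals generate the fractional ideal of the $L$-factor (\cite[Section 9]{JPS83}). At $v$ we take spherical vectors, and $z$ multiplies the nonzero unramified integral by $\hat z(\Xi_v'^\vee)\neq0$.

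Let $t\in\hat\BZ^\times$ satisfy $\sigma(\psi_f(x))=\psi_f(tx)$. For a Whittaker function $W$ on $\GL_n(\BA_f)$ put
\[
\s W(g):=\sigma\big(W(\mathrm{diag}(t^{1-n},\dots,t^{-1},1)g)\big).
\]
By the uniqueness of Whittaker functionals, $W_{u^\sigma}=c\cdot\s W_u$ and $W'_{u'^\sigma}=c'\cdot\s W'_{u'}$. Here $c\neq0$ depends only on $\sigma,A,\eps(B)$, and $c'\neq0$ only on $\sigma,B$.

Each local integral is a Laurent series in $q^{-s}$ whose coefficients are finite sums. So $\sigma$ carries the local fractional ideals, and hence the local $L$-factors, to those of the conjugate data. A change of variables gives
\[
\Psi^\circ(\s W,\s W')=\sigma\big(\omega_{\Xi'}(t)\,\Psi^\circ(W,W')\big),
\]
where $\omega_{\Xi'}$ is the central character. Insert \eqref{eq:unfold} into both sides of Proposition \ref{prop:symbol} and cancel $\sigma(\Psi^\circ(W_{zu},W'_{u'}))$. We obtain the theorem with $c_1=c$, since all remaining constants depend only on $\sigma$, $A_\infty$ and $B$. \qed

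\section{Proof of Theorem \ref{thm:NV}}\label{sec:NV}

In this section $F:=\Rk^+$.

\subsection{Cusp forms on symplectic groups}

We produce a cusp form with a nonzero period by projecting a restricted automorphic form with a matrix coefficient. This device goes back to \cite{HL98} and \cite{Pr07}. We apply it to the integral of S. Gelbart and I. Piatetski-Shapiro (\cite[Part B]{GPR87}; see also \cite{GRS98}).

Let $\tau_1,\dots,\tau_t$ be unitary cuspidal automorphic representations of general linear groups over $F$, of total rank $M$. Assume that $\tau_1,\dots,\tau_t,\tau_1^\vee,\dots,\tau_t^\vee$ are pairwise non-isomorphic, and put $\tau=\tau_1\times\dots\times\tau_t$. Let $G=\Sp_{2M}$, with metaplectic cover $\tilde G$, Siegel parabolic subgroup $P$ and standard maximal unipotent subgroup $U$. Let $\omega_\psi$ be the Weil representation, with theta series $\theta$. Let $I(s)$ be the genuine representation induced from $\tau|\det|^s$ on $P$, with the Weil factor chosen to cancel that of $\omega_\psi$.

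The Eisenstein series $\mathcal E(\cdot,s)$ on $I(s)$ is holomorphic at $s=0$, which lies on the unitary axis (\cite[IV.1.11]{MW95}). It is injective on $I(0)$, because the terms of its constant term belong to distinct cuspidal data.

\begin{lemma}\label{lem:period}
Let $\lambda_1>\dots>\lambda_M>0$ be integers such that $\lambda_M$ and all $\lambda_j-\lambda_{j+1}$ are sufficiently large. There is a cuspidal automorphic representation $\varrho$ of $G(\BA_F)$, whose archimedean components are discrete series with infinitesimal character $\lambda$, such that
\begin{equation}\label{eq:FJ}
\int_{G(F)\backslash G(\BA_F)}\varphi(g)\,\theta(g)\,\mathcal E(g,s)\,dg
\end{equation}
is nonzero at $s=0$ for some $\varphi\in\varrho$ and some choice of data.
\end{lemma}

\begin{proof}
Consider the Hilbert space $\mathcal H:=\omega_{\psi,\infty}\widehat\otimes I(0)_\infty$, a representation of $\tilde G_\infty\times\tilde G_\infty$. Its restriction to the diagonal is unitarily induced from $\omega_{\psi,\infty}|_P\otimes\tau_\infty$. In the Schr\"odinger model, $\omega_{\psi,\infty}|_P$ is induced from a character of the product of the mirabolic subgroup of $\GL_M$ and the unipotent radical of $P$. The restriction of the unitary generic representation $\tau_\infty$ to the mirabolic subgroup contains the representation unitarily induced from a generic character (\cite[Section 3]{JS81}). By induction in stages, $\mathcal H$ contains $L^2(U_\infty\backslash G_\infty,\psi_U)$ for a generic character $\psi_U$.

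There is a $\psi_U$-generic discrete series representation $\delta$ with infinitesimal character $\lambda$ at every place (\cite{Vo78}), and it is a summand of this $L^2$-space (\cite[Chapter 15]{Wa92}). Let $e\in\delta$ be a $K$-finite unit vector, where $K$ is maximal compact. Put $\phi(h):=d(\delta)\overline{\langle\delta(h)e,e\rangle}$, with $d(\delta)$ the formal degree. Taking $\lambda$ far from the walls makes $\phi$ decay faster than any prescribed power of the norm (\cite{Mi77}). In particular $\phi$ is integrable, and it acts on $\mathcal H$ through the diagonal by a nonzero projection. Choose a $K\times K$-finite pure tensor $x\in\mathcal H$ with $\phi x\neq0$.

Fix a nonzero vector in $I(0)_f$, and a finite adelic Schwartz function whose even and odd parts are both nonzero. The theta map is injective on even functions. So
\[
y\mapsto\Phi_y(g_1,g_2):=\theta(g_1)\mathcal E(g_2,0)
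\]
extends to a continuous injective map on the smooth vectors of $\mathcal H$. Its values have moderate growth, with an exponent independent of $y$ and $\lambda$. Hence
\[
\Psi(g_1,g_2):=\int_{G_\infty}\phi(h)\,\Phi_x(g_1h,g_2h)\,dh
\]
converges absolutely. For a test function $a$ on $\tilde G_\infty\times\tilde G_\infty$, right convolution of $\Psi$ by $a$ gives $\Phi_{a\phi x}$. This is nonzero for some $a$, so $\Psi\neq0$. Since $G(F)$ is dense in $G_\infty$, we may translate the finite data so that $\Psi(1,1)\neq0$.

Put $f_0(g):=\Phi_x(g,g)$ and $f(g):=\Psi(g,g)$. Then $f$ is the right convolution of $f_0$ by $\phi$. It is a nonzero automorphic form, and it is $\delta$-isotypic at infinity. It is cuspidal, because the integrals of $\phi$ over cosets of unipotent radicals vanish (Harish-Chandra). Since $\phi$ is a self-adjoint idempotent, $\int\bar f f_0=\int|f|^2\neq0$. Some irreducible component $\varphi$ of $\bar f$ therefore has the required property.
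\end{proof}

\begin{prop}\label{prop:Sigma}
Suppose that $M$ is even, and let $R>0$. There is a self-dual tempered block $\Sigma$ over $F$, of odd rank and trivial sign, whose exponents are at least $R$ apart, such that $L(\frac12,\Sigma\times\tau_i)\neq0$ for all $i$.
\end{prop}

\begin{proof}
Take $\varrho$ from Lemma \ref{lem:period}, with $0,\pm\lambda_1,\dots,\pm\lambda_M$ at least $R$ apart. We recall the unfolding of \eqref{eq:FJ}, which does not require $\tau$ to be cuspidal. After unfolding $\mathcal E$ along $P$, the zero term of the theta series contributes nothing, since $\varphi$ is cuspidal. The other terms form a single orbit. They give a Fourier coefficient of $\varphi$ that is cuspidal on the mirabolic subgroup of $\GL_M$. Expanding it yields an integral over $U(\BA_F)\backslash G(\BA_F)$ of the Whittaker functions of $\varphi$ and $\tau$. So $\varrho$ is globally generic. For factorizable data, the unramified computation of \cite{GPR87} and \cite{GRS98} shows that \eqref{eq:FJ} equals
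\begin{equation}\label{eq:euler}
\frac{L^S(s+\frac12,\varrho\times\tau)}{L^S(2s+1,\tau,\mathrm{Sym}^2)}\prod_{v\in S}Z_v(s).
\end{equation}

By \cite[Section 7]{CKPS04}, $\varrho$ has a strong transfer $\Sigma_1\boxplus\dots\boxplus\Sigma_l$ to $\GL_{2M+1}$, where the $\Sigma_j$ are unitary, cuspidal and self-dual. Its exponents are $0,\pm\lambda_1,\dots,\pm\lambda_M$. So the $\Sigma_j$ are self-dual blocks over a totally real field, and they are tempered at all places (\cite{Ca12}, after base change to a CM field). By the description of the local transfer in \cite[Sections 7 and 10]{CKPS04}, every $\varrho_v$ is tempered.

The exponents of the unitary generic representation $\tau_v$ are less than $\frac12$ in absolute value. Use the Iwasawa decomposition and the usual bounds for Whittaker functions. The modulus characters cancel, and the Weil representation contributes $|\det|^{1/2}$. So for some $\vartheta<\frac12$, the integrand of $Z_v(s)$ on the diagonal torus is bounded by $\prod_i|t_i|^{\mathrm{Re}(s)+\frac12-\vartheta}$ times a rapidly decreasing function of $(t_1/t_2,\dots,t_{M-1}/t_M,t_M)$. Hence $Z_v(s)$ is holomorphic at $s=0$.

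The denominator in \eqref{eq:euler} has no zero at $s=0$ (\cite{Sha81}, \cite{Sha97}). Since \eqref{eq:FJ} is nonzero there, so is the numerator. Its factors $L^S(s+\frac12,\Sigma_j\times\tau_i)$ are holomorphic at $s=0$, so none of them vanishes.

A self-dual block of odd rank has the exponent $0$. So exactly one $\Sigma_j$ has odd rank, and we call it $\Sigma$. At a real place, the parameter of $\varrho$ has trivial determinant, while each of its $M$ two-dimensional summands has determinant $\mathrm{sgn}$. As $M$ is even, $\Sigma$ has trivial sign.
\end{proof}

\subsection{Descent to $\Rk$}

Let $L$ be the Galois closure of $\Rk/F$, which is solvable. The extension $\Rk/F$ need not be a cyclic tower, so we pass to $L$ and descend. In general, solvable descent is known only up to a twist (\cite{Ra02}). In our case the descent is canonical.

\begin{lemma}\label{lem:descent}
Let $\Sigma$ be a self-dual block of odd rank over $F$, with central character $\omega$. Then $\Sigma_L$ is cuspidal. For each field $E$ with $F\subset E\subset L$, there is a unique self-dual cuspidal representation over $E$, with central character $\omega_E$, whose base change to $L$ is $\Sigma_L$.
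\end{lemma}

\begin{proof}
We use \cite[Chapter 3]{AC89}. Suppose that cuspidality is first lost in a cyclic step of prime degree $\ell$. Then $\ell$ is odd, and the base change is a sum of $\ell$ conjugate blocks of odd rank. Duality fixes one of them, hence all. So each has the exponent $0$, contrary to regularity.

For the second assertion we use induction on $[L:E]$. Choose a cyclic extension $E'/E$ of prime degree $\ell$ inside $L$. The representation over $E'$ is invariant under $\Gal(E'/E)$ by uniqueness. So it has $\ell$ descents to $E$, which are permuted simply transitively by the characters of $\Gal(E'/E)$.

If $\ell$ is odd, exactly one descent is self-dual. Its central character is quadratic and differs from $\omega_E$ by a character of order dividing $\ell$, so it equals $\omega_E$. If $\ell=2$, exactly one descent has central character $\omega_E$, because the rank is odd. Its dual has the same property, so it is self-dual.
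\end{proof}

We now prove Theorem \ref{thm:NV}. List the distinct cuspidal constituents of the representations $\AI_{L/F}(\pi_{i,L})$. They are unitary. If necessary, add one more unitary character to make the total rank even. Let $\phi$ be a character of $F$ of sufficiently large odd prime order, and let $\tau_1,\dots,\tau_t$ be the twists by $\phi$ of the listed representations. A comparison of central characters shows that no $\tau_i$ is isomorphic to any $\tau_j^\vee$.

Let $\Sigma$ be given by Proposition \ref{prop:Sigma}. Let $\Theta$ be the twist by $\phi_\Rk$ of the representation over $\Rk$ given by Lemma \ref{lem:descent}. It is a tempered block of weight $0$, and its exponents at $\iota$ are those of $\Sigma$ at $\iota|_F$. Its sign is determined by its exponents and its central character, so it is trivial.

The partial $L$-function $L^S(s,\pi_{i,L}\times\Theta_L)$ is a product of functions $L^S(s,\tau_j\times\Sigma)$, so it is nonzero at $s=\frac12$. On the other hand, factor it along a cyclic tower from $\Rk$ to $L$. This writes it as $L^S(s,\pi_i\times\Theta)$ times Rankin--Selberg $L$-functions of unitary cuspidal representations, which are holomorphic at $s=\frac12$. Hence $L(\frac12,\pi_i\times\Theta)\neq0$. \qed

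\end{document}
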